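\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\frob}{\mathrm{Frob}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}

\title[Twisted Fermat curves of odd degree]{Effective Mordell for twisted
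Fermat curves of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    We show that the rational points on $ax^N+by^N+cz^N=0$ can be computed,
    for arbitrary coefficients, when $N$ is any multiple of $9$ and for
    almost all multiples $N$ of $3$. We prove the same for a positive
    proportion of the superelliptic curves $y^{15}=f(x)$ with $f$ of any
    given degree at least $3$.
\end{abstract}

\maketitle

\section{Introduction}

By Faltings' theorem \cite{Faltings83}, a curve of genus at least $2$ over a
number field has finitely many rational points. The effective Mordell problem
asks for a procedure that is guaranteed to find them, or equivalently for a
computable bound on their height. It is open even for the twisted Fermat curves
\begin{equation}\label{eqn fermat}
    ax^N+by^N+cz^N=0, \qquad a,b,c \in \Z\setminus\{0\},\ N\geq 4.
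\end{equation}
Descent, Chabauty's method and Frey curves often succeed on a given equation,
but none of them is known to succeed always. Alp\"oge and Lawrence
\cite{AlpogeLawrence24} have given an algorithm for all curves, whose
termination depends on the Hodge, Tate and Fontaine--Mazur conjectures.
Unconditionally, Alp\"oge \cite{Alpoge21}, extending work of von K\"anel
\cite{vonKanel21} over $\Q$, solved the problem for curves that carry a
non-isotrivial family of abelian varieties of $\GL_2$-type over a totally real
field of odd degree. His example $x^6+4y^3=a^2$ comes from the triangle group
$(3,6,6)$. Only eleven cocompact triangle groups can be realized over a totally
real field, as was conjectured by McMullen and proved by Calegari and Chen
\cite{CalegariChen24}. We know of no odd $N$ for which the problem has been
solved for all the curves (\ref{eqn fermat}).

In this paper we solve it for $N=9,15,21,27,\ldots$, more precisely for all
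multiples of $9$ and for all multiples of $3$ outside a set of density zero.
The proof has two main ingredients. The first is a family of hypergeometric
abelian varieties which serves as a Frey variety in the sense of Darmon
\cite{Darmon00}, but which never degenerates. Its exponents are those of a
Hodge class on the Fermat surface found by Aoki and Shioda \cite{AokiShioda83},
and its monodromy is not the uniformizing representation of a triangle group.
Except in degree $9$, this family leads to totally real fields of even degree,
where \cite{Alpoge21} does not apply, because a Hilbert newform over such a
field is not known to come from an abelian variety. The second ingredient
removes this obstacle. We show that, after permuting the three terms of the
equation, the newform is always supercuspidal at a place above $3$. Since the
parity of the degree then plays no role, we can also treat superelliptic curves
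whose branch points have generic Galois group. We do not treat exponents prime
to $3$, and our bounds are computable rather than explicit.

Section \ref{section heights} contains the height bound that we need, Theorem
\ref{thm height}, which is obtained by eliminating Galois representations
modulo prime powers. Section \ref{section family} introduces the hypergeometric
family and studies its reduction, in particular at $3$. The Diophantine
results, Theorems \ref{thm fermat} and \ref{thm other}, are stated and proved
in Section \ref{section fermat}. We close in Section \ref{section necessity} by
explaining why the method needs a factor $3$ in an odd exponent.

\section{Height bounds from representations modulo prime powers}
\label{section heights}

Throughout, $m$ is an odd prime, $n=3m$, $\zeta=e^{2\pi i/n}$, $E=\Q(\zeta)$
and $\calO=\Z[\zeta]$. Let $K$ be a totally real number field and put
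\[ L=K(\zeta), \qquad F=K(\zeta+\zeta^{-1}). \]
We write $G_L$ for the absolute Galois group of $L$, and we fix a complex
conjugation $\iota\in G_F$. The cyclotomic character is denoted by $\epsilon$;
it has Hodge--Tate weight $1$. For a prime $v$ of $L$, let $q_v$ be its norm and
$\frob_v$ an arithmetic Frobenius element. Let $S$ be a finite set of rational
primes containing $2$ and the primes that ramify in $L$. We write $v\notin S$
if $v$ lies above no prime of $S$. The stable Faltings height is denoted by
$h_{\mathrm{Fal}}$.

\begin{definition}\label{defn admissible}
    The pair $(n,K)$ is {\em admissible} if one of the following holds.
    \begin{enumerate}[label=(\Alph*)]
        \item $n=9$ and $[K:\Q]$ is odd.
        \item $m\geq 5$, the order of $3$ modulo $m$ is even, and $K$ has a
            place with completion $\Q_3$.
    \end{enumerate}
\end{definition}

In case (A) the degree of $F$ is odd. In case (B) we fix a place of $K$ as in
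the definition and a place $\pp$ of $L$ above it. Let $2f$ be the order of $3$
modulo $m$. The Galois group of $L_\pp=\Q_3(\zeta)$ over $\Q_3$ is
$(\Z/3\Z)^*\times\langle 3\rangle$, and the first factor is the inertia group.
This Galois group contains $-1$, with fixed field $F_\pp$. Hence the residue
field of $F_\pp$ has
\begin{equation}\label{eqn residue field}
    3^f\equiv -1 \pmod m
\end{equation}
elements.

\begin{definition}\label{defn acceptable}
    Let $(n,K)$ be admissible, let $\ell\notin S$ be a prime and let $r\geq1$.
    A continuous representation $\rho:G_L\rightarrow\GL_2(\calO/\ell^r)$ is
    {\em acceptable} if
    \begin{enumerate}[label=(\alph*)]
        \item the $G_L$-module $(\calO/\ell^r)^2$ is the generic fibre of a
            finite flat group scheme over $\calO_L[1/S]$,
        \item $\det\rho=\epsilon$,
        \item there is a symmetric matrix $J\in\GL_2(\calO/\ell^r)$ with
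            ${}^t\!\rho(g)\,J\,\rho(\iota g\iota)=\epsilon(g)J$ for all
            $g\in G_L$,
        \item in case (B), for every prime $\lambda|\ell$ of $\calO$, the
            image of the inertia group $I_\pp$ in $\PGL_2(\calO/\lambda)$ has
            order divisible by $m$.
    \end{enumerate}
    An abelian variety $A/L$ of dimension $\varphi(n)$ with an embedding
    $\calO\rightarrow\End_L(A)$ is {\em acceptable} if it has good reduction
    outside $S$ and $A[\ell^r]$ is acceptable for all $\ell\notin S$ and all
    $r$.
\end{definition}

\begin{theorem}\label{thm height}
    Let $(n,K)$ be admissible. There is a number $H$, computable from $n$, $K$
    and $S$, such that $h_{\mathrm{Fal}}(A)\leq H$ for every acceptable
    abelian variety $A/L$.
\end{theorem}

\begin{remark}
    Conditions (a) and (b) say that an $\ell$-adic limit of acceptable
    representations has weight $2$. Condition (c) makes it extend to an odd
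    representation of $G_F$. These three conditions lead to a Hilbert newform.
    Condition (d), or the parity of the degree in case (A), ensures that this
    newform occurs on a Shimura curve.
\end{remark}

\begin{remark}
    In case (A), Theorem \ref{thm height} is in substance Alp\"oge's theorem
    \cite[Theorem 1.1]{Alpoge21}. We prove both cases together by the search
    procedure of \cite{AlpogeLawrence24}, with Proposition \ref{prop algebraic}
    below in place of the conjectures assumed there. The passage from
    potential modularity to abelian varieties goes back to Taylor
    \cite{Taylor02}, and the argument for residual irreducibility to Serre
    \cite{Serre72}.
\end{remark}

We use the following special case of a theorem of Barnet-Lamb, Gee, Geraghty
and Taylor.

\begin{theorem}\label{thm BLGGT}
    Let $F$ be a totally real field and $\ell\geq7$ a prime that splits
    completely in $F$. Let $\rho:G_F\rightarrow\GL_2(\Qlbar)$ be continuous
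    and unramified almost everywhere. Assume that
    \begin{itemize}
        \item $\det\rho=\epsilon$,
        \item $\rho$ is crystalline with Hodge--Tate weights $0$ and $1$ at
            each place above $\ell$,
        \item $\overline{\rho}|_{G_{F(\zeta_\ell)}}$ is irreducible,
        \item $\rho$ is irreducible on every open subgroup of $G_F$.
    \end{itemize}
    Then there is a finite totally real Galois extension $F'/F$ with the
    following property. For every intermediate field $F''$ with $\Gal(F'/F'')$
    solvable, $\rho|_{G_{F''}}$ is attached to a cuspidal Hilbert newform of
    parallel weight $2$.
\end{theorem}
\begin{proof}
    For $F''=F'$ this is \cite[Theorem C]{BLGGT14}, since crystalline
    representations in the Fontaine--Laffaille range are potentially
    diagonalizable. The general case follows by solvable descent
    \cite[Lemma 2.2.2]{BLGGT14}.
\end{proof}

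For $v\notin S$, let $\mathcal{A}_v$ be the finite set of totally real elements
of $\calO$ all of whose conjugates have absolute value at most $2\sqrt{q_v}$.
For an abelian variety $B/L$ with good reduction at $v$, let $\tr_v(B)\in\Z$ be
the trace of $\frob_v$ on its Tate modules. For an algebraic number $\alpha$,
let $\av(\alpha)\in\Q$ be the mean of its conjugates.

We recall that if a number field acts on $B$, then the trace and determinant of
$\frob_v$ relative to that field lie in the field and do not depend on $\ell$
\cite[Chapter II]{Ribet76}. In particular, if $A$ is acceptable, then the
$\calO$-linear trace $a_v(A)$ lies in $\mathcal{A}_v$, by (b) and the Weil
bounds, and
\[ \tr_v(A)=\varphi(n)\av(a_v(A)). \]

\begin{proposition}\label{prop algebraic}
    Let $(n,K)$ be admissible and let $a_v\in\mathcal{A}_v$ be given for all
    $v\notin S$. Assume that for every $\ell\notin S$ there is a representation
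    $\rho_\ell:G_L\rightarrow\GL_2(\calO\otimes\Z_\ell)$ such that
    \begin{itemize}
        \item $\rho_\ell \bmod \ell^r$ is acceptable for all $r$,
        \item $\tr\rho_\ell(\frob_v)=a_v$ for all $v\notin S$ with
            $v\nmid\ell$.
    \end{itemize}
    Then there is a nonzero abelian variety $B/L$, with good reduction outside
    $S$, such that for all $v\notin S$
    \begin{equation}\label{eqn traces}
        \tr_v(B)=\dim(B)\av(a_v).
    \end{equation}
\end{proposition}
\begin{proof}
Let $\widetilde{L}$ be the Galois closure of $L$ over $\Q$, and fix a prime
$\ell_0\notin S$ that splits completely in $\widetilde{L}$. Let $\Lambda$ be
the set of primes $\ell\geq7$ outside $S$ that split completely in
$\widetilde{L}$ and are congruent to $\ell_0$ modulo
$(\ell_0^2-1)\prod_{p\in S}p$. It is infinite by Chebotarev's theorem. For
$\ell\in\Lambda$, each prime of $S$ divides $\ell^2-1$ and $\ell_0^2-1$ to the
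same power. For each $\ell\in\Lambda$ choose an embedding
$\widetilde{L}\rightarrow\Q_\ell$. It determines a prime $\lambda$ of $\calO$
and a component $\rho_\lambda:G_L\rightarrow\GL_2(\Z_\ell)$ of $\rho_\ell$. By
(a) and \cite[Proposition 2.3.1]{Raynaud74}, $\rho_\lambda$ comes from an
$\ell$-divisible group at each place above $\ell$. So it is crystalline there,
and by (b) its weights are $0$ and $1$.

We first prove the following claim: for some $\ell\in\Lambda$ there is an
abelian variety $B_1$ over a finite extension $L_1/L$ such that
$\rho_\lambda|_{G_{L_1}}$ and $V_\ell(B_1)$ have a common constituent over
$\Qlbar$.

The Lie algebra of the image of the semisimplification of $\rho_\lambda$ is
reductive, so it is abelian or contains $\mathfrak{sl}_2(\Q_\ell)$. Suppose it
is abelian for some $\ell\in\Lambda$. Then over a finite extension of $L$ the
constituents of $\rho_\lambda$ are characters with Hodge--Tate weights in
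$\{0,1\}$. They come from algebraic Hecke characters
\cite[Chapter III]{Serre68}, which have weight $1$ because
$a_v\in\mathcal{A}_v$. Their infinity types are therefore CM types, and they
occur in the Tate modules of abelian varieties with complex multiplication
\cite{Shimura71}. This gives the claim. So we may assume that for all
$\ell\in\Lambda$ the image of $\rho_\lambda$ contains an open subgroup of
$\SL_2(\Z_\ell)$.

\emph{Residual irreducibility.}
Suppose that for every $\ell\in\Lambda$ the reduction
$\overline{\rho}_\lambda$ has a constituent
$\theta:G_L\rightarrow\F_{\ell^2}^*$. Let $\nu$ be the product of $\ell_0^2-1$
and the numbers $q_v-1$ for $v$ above $S$. By local class field theory and the
choice of $\Lambda$, the character $\theta^\nu$ is unramified away from $\ell$.
On each inertia group above $\ell$ we have $\theta=1$ or $\theta=\epsilon$, by
\cite[Corollaire 3.4.4]{Raynaud74}. Identify the places above $\ell$ with the
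embeddings $L\rightarrow\widetilde{L}$, and let $\Phi$ be the set of those for
which $\theta=\epsilon$ on inertia. Let $h_L$ be the class number of $L$, and
write $v^{h_L}=(\pi_v)$ for $v\notin S$. For $v\nmid\ell$, Artin reciprocity
says that $\theta(\frob_v)^{\nu h_L}$ is the reduction of
\[ \beta_v=\prod_{\sigma\in\Phi}\sigma(\pi_v)^\nu\in\widetilde{L}. \]
Some $\Phi$ occurs for infinitely many $\ell$; we fix it. If $\alpha,\alpha'$
are the roots of $X^2-a_vX+q_v$, then
$(\alpha^{\nu h_L}-\beta_v)(\alpha'^{\,\nu h_L}-\beta_v)$ is divisible by
infinitely many primes, so it is zero. As $\alpha\alpha'=q_v$, both
$\alpha^{\nu h_L}$ and $\alpha'^{\,\nu h_L}$ lie in $\widetilde{L}$. By
Chebotarev's theorem, for $\ell\in\Lambda$ and all $g\in G_L$ the eigenvalues
of $\rho_\lambda(g)^{\nu h_L}$ lie in $\Q_\ell$. This is false for an element
of infinite order in a nonsplit torus of $\SL_2(\Z_\ell)$.

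We can therefore fix $\ell\in\Lambda$ with $\overline{\rho}_\lambda$ absolutely
irreducible. It remains so on $G_{L(\zeta_\ell)}$. Otherwise it would be
isomorphic to its twist by $\epsilon^{(\ell-1)/2}$, and the ratio of its two
tame characters at a place above $\ell$ would have order $2$. But by (a), (b)
and \cite[Corollaire 3.4.4]{Raynaud74}, this ratio has order $\ell-1$ or
$\ell+1$.

\emph{Extension to $G_F$.}
By compactness, (c) holds for $\rho_\lambda$ with a symmetric matrix
$J\in\GL_2(\Z_\ell)$. Put
$\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and
$P=\Omega^{-1}J$. Since ${}^t\!X\Omega X=\det(X)\Omega$ for every $2\times2$
matrix $X$, conditions (b) and (c) give
\[ \rho_\lambda(\iota g\iota)=P^{-1}\rho_\lambda(g)P. \]
As $J$ is symmetric, $P$ has trace $0$. After scaling $P$ by an element of
$\Qlbar^{\,*}$ we have $P^2=1$ and $\det P=-1$. Sending $\iota$ to $P$ extends
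$\rho_\lambda$ to a representation $\rho$ of
$G_F=G_L\rtimes\langle\iota\rangle$ with $\det\rho=\epsilon$. It satisfies the
assumptions of Theorem \ref{thm BLGGT}. Let $F'$ be the resulting field.

\emph{The Shimura curve.}
In case (A), let $F''$ be the fixed field of a Sylow $2$-subgroup of
$\Gal(F'/F)$. Then $F''$ has odd degree. In case (B), let $F''$ be the fixed
field of a decomposition group above $\pp$. Then $F''$ has a place above $\pp$
with completion $F_\pp$. In both cases $\rho|_{G_{F''}}$ is attached to a
Hilbert newform of parallel weight $2$.

In case (B), the restriction of $\rho$ to $G_{F_\pp}$ is irreducible. Indeed,
by (d) there is an element of $I_\pp$ whose eigenvalues modulo $\lambda$ have a
ratio of order $m$. If the restriction were reducible, this ratio would be a
value on inertia of a character of $G_{F_\pp}$. But by
(\ref{eqn residue field}) the unit group of $F_\pp$ has no quotient of order
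$m$. By local-global compatibility \cite{Carayol86}, \cite{Taylor89}, the
newform is supercuspidal at this place.

So either $F''$ has odd degree, or the newform is square integrable at a finite
place. It then transfers to a quaternion algebra over $F''$ that is split at
exactly one real place. By \cite{Carayol86}, $\rho|_{G_{F''}}$ occurs, up to a
twist of finite order, in the Tate module of the Jacobian of a Shimura curve.
This proves the claim.

\emph{The traces.}
By the claim and Frobenius reciprocity, an irreducible constituent $\rho_0$ of
$\rho_\lambda\otimes\Qlbar$ occurs in $V_\ell(B)\otimes\Qlbar$ for a simple
factor $B$ of the Weil restriction of $B_1$ to $L$. Let $Z$ be the centre of
$\End_L(B)\otimes\Q$, and let $b_v\in Z$ be the $Z$-linear trace of $\frob_v$.
By \cite{Faltings83}, the isotypic components of $V_\ell(B)\otimes\Qlbar$ are
the eigenspaces of $Z$. They have equal dimensions, and $\frob_v$ has trace
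$\sigma(b_v)$ on the one that belongs to the embedding $\sigma$. Hence for
almost all $v$
\[ \frac{\tr_v(B)}{2\dim B}=\frac{\av(\tr\rho_0(\frob_v))}{\dim\rho_0}
   =\frac{\av(a_v)}{2}. \]
For the last equality when $\dim\rho_0=1$, note that the roots of
$X^2-a_vX+q_v$ are complex conjugates of each other. By Chebotarev's theorem,
for every $\ell\notin S$ the representation $V_\ell(B)^{\varphi(n)}$ is the
semisimplification of $\dim B$ copies of $\rho_\ell$, viewed over $\Q_\ell$.
So $B$ has good reduction outside $S$ by the criterion of
N\'eron--Ogg--Shafarevich, and (\ref{eqn traces}) holds for all $v\notin S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm height}]
We use three standard facts. The algorithms behind them are described in
\cite{AlpogeLawrence24}.
\begin{itemize}
    \item The representations $G_L\rightarrow\GL_2(\calO/\ell^r)$ that are
        unramified outside $S\cup\{\ell\}$ can be listed, by the theorem of
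        Hermite and Minkowski. Conditions (a)--(d) can be tested on each of
        them. For (a) one inspects the finitely many orders of bounded
        discriminant in the Hopf algebra of the generic fibre.
    \item The nonzero abelian varieties over $L$ with good reduction outside
        $S$ can be enumerated, with repetitions, as $B_1,B_2,\ldots$. For each
        of them we can compute Frobenius traces and an upper bound for the
        height.
    \item For each $d$ there is a computable finite set $T(d)$ of primes
        $v\notin S$ such that two of these abelian varieties, of dimension $d$
        and with the same traces on $T(d)$, are isogenous
        \cite[proof of Satz 5]{Faltings83}.
\end{itemize}

Let $T_r$ be the set of primes $v\notin S$ with $q_v\leq r$. A {\em candidate
of depth $r$} is a tuple $(a_v)\in\prod_{v\in T_r}\mathcal{A}_v$ such that, for
every prime $\ell\leq r$ outside $S$, some acceptable representation modulo
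$\ell^r$ has trace $a_v$ at every $v\in T_r$ with $v\nmid\ell$. The candidates
of depth $r$ form a finite computable set, and a candidate of depth $r+1$
restricts to one of depth $r$. We call a candidate of depth $r$ {\em explained}
if there is an $i\leq r$ such that $T(\varphi(n)\dim B_i)\subset T_r$ and
(\ref{eqn traces}) holds for $B=B_i$ and all $v\in T(\varphi(n)\dim B_i)$. If
the restriction of a candidate is explained, so is the candidate.

For $r=1,2,\ldots$ we test whether all candidates of depth $r$ are explained,
and we stop when they are. Suppose that we never stop. By K\H{o}nig's lemma
there is a family $(a_v)_{v\notin S}$ whose restriction to every $T_r$ is an
unexplained candidate. For fixed $\ell\notin S$ and $r\geq\ell$, the acceptable
representations modulo $\ell^r$ with these traces on $T_r$ form an inverse
system of nonempty finite sets. An element of its limit is a representation
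$\rho_\ell$ as in Proposition \ref{prop algebraic}. The abelian variety given
by that proposition explains the candidates for large $r$, which is a
contradiction.

So we stop at some depth $r$. If $A$ is acceptable, then $(a_v(A))_{v\in T_r}$
is a candidate, and it is explained by some $B_i$ with $i\leq r$. Then
$A^{\dim B_i}$ and $B_i^{\varphi(n)}$ are isogenous. By the isogeny estimate of
Masser and W\"ustholz, in the form \cite[Th\'eor\`eme 1.4]{GaudronRemond14},
there is an isogeny between them of degree at most a number $\kappa_i$ that is
computable from $B_i$, $n$ and $L$. Therefore
\[ \dim(B_i)\,h_{\mathrm{Fal}}(A)\leq
   \varphi(n)\,h_{\mathrm{Fal}}(B_i)+\tfrac12\log\kappa_i, \]
and we take for $H$ the largest of the resulting bounds.
\end{proof}

\section{A hypergeometric family and its reduction at $3$}
\label{section family}

In this section we construct acceptable abelian varieties. Put $u=1$ if $m=3$
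and $u=3$ if $m\geq5$, so that $m\nmid 2u$. For $t\in K\setminus\{0,1\}$, let
$C_t$ be the smooth projective model of
\begin{equation}\label{eqn curve}
    Y^n=X^{u+m}(X-1)^{-3u}(X-t)^u.
\end{equation}
This is a geometrically connected $\mu_n$-cover of the line. Its exponents at
$t,0,\infty,1$ are
\[ (e_t,e_0,e_\infty,e_1)\equiv(u,\ u+m,\ u+2m,\ -3u) \pmod n. \]
None of them, and no sum of two of them, is divisible by $n$. When $m\geq5$,
the substitution $X=w^3$, $Y=wz$ gives a second equation for $C_t$,
\begin{equation}\label{eqn tame model}
    z^m=\frac{w^3(w^3-t)}{(w^3-1)^3},
\end{equation}
on which $\mu_n=\mu_3\times\mu_m$ acts by scaling $w$ and $z$.

The {\em primitive part} of a $\mu_n$-module is the kernel of the $n$-th
cyclotomic polynomial evaluated at a generator of $\mu_n$. Let $A_t$ be the
identity component of the primitive part of $\jac(C_t)$. It is defined over
$K$, and $\calO$ acts on it over $L$.

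\begin{lemma}\label{lem hodge}
    Every embedding of $E$ occurs exactly once in the Lie algebra of $A_t$. In
    particular $\dim A_t=\varphi(n)$.
\end{lemma}
\begin{proof}
    By the Chevalley--Weil formula, the multiplicities are the numbers
    $-1+\sum_i\{je_i/n\}$ for $j\in(\Z/n\Z)^*$, where $\{\cdot\}$ is the
    fractional part. Put $s=ju/n$. As $3\nmid j$ and $3s\notin\Z$, the sum is
    \[ \{s\}+\{s+\tfrac13\}+\{s+\tfrac23\}+\{-3s\}
       =(1+\{3s\})+(1-\{3s\})=2. \qedhere \]
\end{proof}

We recall the stable reduction of a tame cyclic cover. Let $k$ be a finite
extension of $\Q_p$ that contains $\mu_d$, where $p\nmid d$. Let $C$ be the
curve $z^d=f(w)$, where $f\in k(w)$ has all its zeros and poles in $\PP^1(k)$.
A closed disc $D=\{v(w-w_0)\geq v(\delta)\}$, with $w_0\in k$ and
$\delta\in k^*$, has the coordinate $W=(w-w_0)/\delta$. Write
$f=\gamma_Df_D(W)$, where $\gamma_D\in k^*$ and $f_D$ reduces to a nonzero
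rational function $\overline{f}_D$. Let $C_D/\overline{\F}_p$ be the smooth
projective, possibly disconnected, curve $Z^d=\overline{f}_D(W)$.

\begin{lemma}\label{lem tame}
    The abelian part of the semistable reduction of $\jac(C)$ is
    $\prod_D\jac(C_D)$. Thus for $\ell\neq p$ the sum of the
    $V_\ell(\jac(C_D))$ is a subquotient of $V_\ell(\jac(C))$, compatibly with
    automorphisms of $C$ that permute the discs. An element $\tau$ of the
    inertia group of $k$ acts on the summand of $D$ as the covering
    transformation $\tau(\gamma_D^{1/d})/\gamma_D^{1/d}\in\mu_d$.
\end{lemma}
\begin{proof}
    Over a finite extension, a semistable model of $C$ is the normalization of
    the stable model of the line marked by $\infty$ and the branch points; see
    \cite[Section 4]{BouwWewers17}. Its components are those of the curves
    $C_D$, with $Z=z/\gamma_D^{1/d}$, for the discs that occur in this model.
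    The other discs give rational curves. The formula for $Z$ gives the action
    of $\tau$.
\end{proof}

\begin{lemma}\label{lem good reduction}
    Let $v\nmid n$ be a prime of $K$ with $n|v(t)$ and $n|u\,v(t-1)$. Then
    $A_t$ has good reduction at the primes of $L$ above $v$.
\end{lemma}
\begin{proof}
    If $v(t)=v(t-1)=0$, then $C_t$ has good reduction. Otherwise we apply
    Lemma \ref{lem tame} to (\ref{eqn curve}) and two discs. One is the unit
    disc. The other has the coordinate $X/t$ if $v(t)\neq0$, and
    $(X-1)/(t-1)$ if $v(t-1)>0$. On each disc exactly two of the four branch
    points coalesce. So $C_D$ has three exponents, all nonzero modulo $n$, and
    its primitive part has rank $1$ over $E\otimes\Q_\ell$. The two discs
    therefore account for all of $V_\ell(A_t)$. Up to sign, each $\gamma_D$ is
    a power of $t$ in the first case, and is $1$ or $(t-1)^{-2u}$ in the
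    second. Its valuation is divisible by $n$, so inertia acts trivially.
\end{proof}

The cover (\ref{eqn curve}) is wild at $3$, but the cover
(\ref{eqn tame model}) is tame there. This allows us to compute enough of the
action of inertia. In the next definition and the two lemmas after it, $v$ is
the valuation on $\overline{\Q}_3$ with $v(3)=1$, and $m\geq5$.

\begin{definition}\label{defn suitable}
    An element $t\in\Q_3\setminus\{0,1\}$ is {\em suitable} if
    \begin{enumerate}[label=(\roman*)]
        \item $v(t-1)\leq0$ and $m\nmid |v(t)|+3$, or
        \item $v(t-1)\geq2$ and $m\nmid 2v(t-1)-3$.
    \end{enumerate}
\end{definition}

\begin{lemma}\label{lem inertia}
    Let $t\in\Q_3$ be suitable and let $\lambda\nmid3$ be a prime of $\calO$.
    Some element of the inertia group of $\Q_3(\zeta)$ acts on
    $V_\lambda(A_t)$ with eigenvalues whose ratio has order $m$.
\end{lemma}
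\begin{proof}
    Let $\omega$ be a primitive cube root of unity and $\pi=\omega-1$, so that
    $v(\pi)=1/2$. Choose $s$ with $s^3=t$. We apply Lemma \ref{lem tame} to
    (\ref{eqn tame model}) over $k=\Q_3(\zeta,s)$, whose ramification index
    over $\Q_3$ is $2$ or $6$. Let $D_1$ be the disc $w=1+\pi W$. On it we have
    \[ w^3-1=\pi^3\,W(W-1)(W-1-\omega), \]
    and the polynomial in $W$ reduces to $W^3-W$. The disc is stable under
    $\mu_3$, and $\omega$ acts on its reduction by $W\mapsto W+1$.

    In case (i) put $j=v(t)$. Then $v(t-1)=\min(0,j)$, and the disc $sD_1$,
    given by $w=s(1+\pi W)$, is disjoint from $D_1$. On $D_1$ the function
    $(w^3-t)/(1-t)$ reduces to $1$, and on $sD_1$ so does $(w^3-1)/(t-1)$.
    This gives the first two rows of Table \ref{table discs}.

    In case (ii) put $j=v(t-1)$, and take $s\in\Q_3$ with $v(s-1)=j-1$. As
    $j>3/2$, both $(w^3-1)/\pi^3$ and $(w^3-t)/\pi^3$ reduce to $W^3-W$ on
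    $D_1$. Let $D_2$ be the disc $w=1+(s-1)W$. As $j-1>1/2$, the three discs
    $\omega^iD_2$ are distinct. On $D_2$ the functions $w^3-1$ and $w^3-t$,
    divided by $3(s-1)$, reduce to $W$ and $W-1$. This gives the last two
    rows.

    \begin{table}[ht]
    \begin{center}
    \begin{tabular}{c|c|c|c}
    case & $D$ & $\overline{f}_D$ & $v(\gamma_D)$ \\ \hline
    (i) & $D_1$ & $(W^3-W)^{-3}$ & $\min(0,j)-9/2$ \\
    (i) & $sD_1$ & $W^3-W$ & $2j+3/2-3\min(0,j)$ \\
    (ii) & $D_1$ & $(W^3-W)^{-2}$ & $-3$ \\
    (ii) & $\omega^iD_2$ & $(W-1)W^{-3}$ & $-2j$
    \end{tabular}
    \caption{Components of the reduction of $C_t$ at $3$.}\label{table discs}
    \end{center}
    \end{table}

    We check that each row has a primitive part of rank $1$. A curve
    $Z^m=(W^3-W)^b$ with $m\nmid b$ has genus $m-1$, so its Tate module has
    dimension $\varphi(n)$. Its quotients by $\mu_3$ and by $\mu_m$ are
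    rational, so only primitive characters of $\mu_n$ occur. These are
    conjugate over $\Q$, so each occurs once. In the last row, each curve has
    three branch points, so its Tate module contains every nontrivial
    character of $\mu_m$ once. The three curves are permuted cyclically by
    $\mu_3$, so together they contain every primitive character of $\mu_n$
    once.

    In each case the two rows therefore give the two eigenvalues of an inertia
    element on $V_\lambda(A_t)$. The two values of $v(\gamma_D)$ differ by
    $2(|j|+3)$ in case (i) and by $2j-3$ in case (ii). Since $t$ is suitable,
    the quotient of the two constants $\gamma_D$ has valuation prime to $m$ in
    $k$. So any inertia element of $k$ that moves the $m$-th roots of a
    uniformizer has the required property.
\end{proof}

The two congruences that are excluded in Definition \ref{defn suitable} are
incompatible with each other. This is why no condition on the coefficients
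will be needed.

\begin{lemma}\label{lem permute}
    For every $t\in\Q_3\setminus\{0,1\}$, one of the six numbers
    \[ t,\quad 1-t,\quad \frac1t,\quad \frac1{1-t},\quad \frac{t-1}{t},
       \quad \frac{t}{t-1} \]
    is suitable.
\end{lemma}
\begin{proof}
    If $v(t)=v(t-1)=0$, then $t$ satisfies (i). Otherwise one of the six
    numbers has valuation $j>0$, and we may assume that it is $t$. If
    $m\nmid j+3$, then $t$ satisfies (i). If $m|j+3$, then $j\geq2$ and
    $2j-3\equiv-9\not\equiv0\pmod m$, so $1-t$ satisfies (ii).
\end{proof}

It remains to arrange conditions (b) and (c) of Definition
\ref{defn acceptable}.

\begin{proposition}\label{prop acceptable}
    Let $(n,K)$ be admissible and let $t\in K\setminus\{0,1\}$. Assume that
    \begin{itemize}
        \item $n|v(t)$ and $n|u\,v(t-1)$ for all primes $v\notin S$ of $K$,
        \item in case (B), the image of $t$ in $\Q_3$ at the chosen place is
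            suitable.
    \end{itemize}
    Then a twist of $A_t$ over $L$ is acceptable.
\end{proposition}
\begin{proof}
By Lemma \ref{lem good reduction}, $A_t/L$ has good reduction outside $S$. Let
$\rho_\ell$ be the $\calO$-linear representation of $G_L$ on $T_\ell(A_t)$.

Let $\ell\notin S$. Then $T_\ell(A_t)$ is an orthogonal direct summand of
$T_\ell(\jac(C_t))$, so the Weil pairing $\langle\ ,\ \rangle$ is perfect on
it. Fix a generator of $\Z_\ell(1)$, and define a perfect skew-hermitian form
$\Psi$ with values in $\calO\otimes\Z_\ell$ by
$\Tr_{E/\Q}(\alpha\Psi(x,y))=\langle\alpha x,y\rangle$ for $\alpha\in\calO$.
Since $A_t$ is defined over $K$, the element $\iota$ acts on $T_\ell(A_t)$. It
is $\calO$-antilinear and changes the sign of the Weil pairing. Hence
\[ \Psi(\iota x,\iota y)=-\overline{\Psi(x,y)}=\Psi(y,x). \]
It follows that $J(x,y)=\Psi(x,\iota y)$ is a perfect symmetric bilinear form.
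For $g\in G_L$ we have $J(gx,\iota g\iota y)=\epsilon(g)J(x,y)$, which is (c).

Next, consider $\psi=\epsilon^{-1}\det\rho_\ell$, for any prime $\ell$. By
Lemma \ref{lem hodge} all its Hodge--Tate weights are $0$, so it has finite
order. Its values at Frobenius elements lie in $E$ and do not depend on $\ell$.
So $\psi$ is a single character $G_L\rightarrow\pm\mu_n$, unramified outside
$S$. Taking determinants in (c) gives $\psi(\iota g\iota)=\psi(g)^{-1}$.

We show that $\psi$ has odd order by taking $\ell=m$. Over $L_1=L(t^{1/3})$ the
curve $C_t$ is a Galois cover of a line, with rational branch points and with
an $m$-group as Galois group; use (\ref{eqn curve}) if $m=3$ and
(\ref{eqn tame model}) if $m\geq5$. Let $U$ be the complement of the branch
points. On $U$, the direct image of the constant sheaf $\F_m$ is a successive
extension of constant sheaves. Moreover $G_{L_1}$ acts trivially on
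$H^1(U_{\overline{\Q}},\F_m)$, because $\mu_m\subset L$. So $G_{L_1}$ acts
unipotently on $H^1(C_{t,\overline{\Q}},\F_m)$, and through a pro-$m$ group on
$T_m(A_t)$. The $m$-adic cyclotomic character of $G_L$ also has pro-$m$ image,
and $L_1/L$ is Galois of degree $1$ or $3$. Hence $\psi^n=1$.

Now twist $A_t$ by the character $\psi^{(n-1)/2}$, with values in
$\mu_n\subset\calO^*$. The twist has good reduction outside $S$, which gives
(a). Its determinant is $\epsilon\psi^n=\epsilon$, which is (b). Condition (c)
persists because $\psi(\iota g\iota)=\psi(g)^{-1}$. Twisting does not change
ratios of eigenvalues, so (d) follows from Lemma \ref{lem inertia}.
\end{proof}

\section{Twisted Fermat equations}\label{section fermat}

Let $\mathcal{P}$ be the set of primes $m\geq5$ modulo which $3$ has even
order,
\[ \mathcal{P}=\{5,7,17,19,29,31,\ldots\}. \]
Our main Diophantine result is as follows.

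\begin{theorem}\label{thm fermat}
    Let $N$ be a positive integer divisible by $9$, or by $3m$ for some
    $m\in\mathcal{P}$. There is an algorithm which, given nonzero integers
    $a,b,c$, terminates and returns all rational points on the projective curve
    \[ ax^N+by^N+cz^N=0. \]
\end{theorem}

\begin{remark}
    The set $\mathcal{P}$ contains every prime $m\equiv\pm5\pmod{12}$, since
    $3$ is not a square modulo such a prime. By a standard sieve bound, the
    theorem therefore covers all but $O(X/\sqrt{\log X})$ of the multiples of
    $3$ up to $X$. Among the odd multiples of $3$ between $9$ and $99$ it
    misses only $33$, $39$ and $69$.
\end{remark}

\subsection{The height of the parameter}
Let $h$ be the absolute logarithmic Weil height.

\begin{lemma}\label{lem compare}
    There are positive constants $c_1,c_2$, depending only on $n$, such that
    $h(t)\leq c_1\max(1,h_{\mathrm{Fal}}(A_t))+c_2$ for all algebraic
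    $t\neq0,1$.
\end{lemma}
\begin{proof}
    The $A_t$ form an abelian scheme over $U=\PP^1\setminus\{0,1,\infty\}$.
    By Zarhin's trick, $(A_t\times A_t^\vee)^4$ is principally polarized, and
    its height is $8h_{\mathrm{Fal}}(A_t)$. On a connected finite \'etale cover
    $U'$ of $U$, its theta constants of a fixed sufficiently divisible level
    define a morphism $\Theta$ from $U'$ to a projective space.

    The morphism $\Theta$ is not constant. If it were, the $A_t$ with
    $t\in U(\C)$ would all be isogenous, and the ratio of two periods of a
    holomorphic eigendifferential would take only countably many values. But
    this ratio is the Schwarz map of a hypergeometric equation, which is a
    local isomorphism \cite[Section 3]{DeligneMostow86}.

    So $\Theta^*\calO(1)$ is ample on the smooth compactification of $U'$, and
    $h(t)$ is bounded by a linear function of $h(\Theta(t'))$, where
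    $t'\in U'$ lies above $t$. The theta height is in turn bounded by an
    explicit linear function of the Faltings height \cite{Pazuki12}.
\end{proof}

\begin{proposition}\label{prop parameter}
    Fix $n$. Let $K$ be a field such that $(n,K)$ is admissible, and let $S$
    be a finite set of primes. Then the set of $t\in K\setminus\{0,1\}$ with
    \[ v(t)\equiv v(1-t)\equiv0\pmod n \quad
       \mbox{for all primes $v\notin S$ of $K$} \]
    is finite, and it can be computed from $K$ and $S$.
\end{proposition}
\begin{proof}
    We may enlarge $S$ so that it is as in Section \ref{section heights}. The
    set in question is stable under the six substitutions of Lemma
    \ref{lem permute}, and these change $h(t)$ by at most $\log2$. So in case
    (B) it is enough to bound $h(t)$ when $t$ is suitable. The stable Faltings
    height does not change under twisting. Hence Proposition
    \ref{prop acceptable} and Theorem \ref{thm height} give a computable bound
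    for $h_{\mathrm{Fal}}(A_t)$, and Lemma \ref{lem compare} gives one for
    $h(t)$. We then test the finitely many elements of $K$ below this bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fermat}]
Choose a divisor $n$ of $N$ with $n=9$, or with $n=3m$ and $m\in\mathcal{P}$.
Then $(n,\Q)$ is admissible. The points with $xyz=0$ are found by extracting
roots. For any other point put
\[ t=-\frac{ax^N}{cz^N}, \qquad\mbox{so that}\qquad 1-t=-\frac{by^N}{cz^N}. \]
Then $t$ belongs to the set of Proposition \ref{prop parameter}, with $S$ the
set of primes dividing $abc$. Each $t$ in that set determines $(x/z)^N$ and
$(y/z)^N$.
\end{proof}

\subsection{Other equations}
Proposition \ref{prop parameter} allows fields $K$ of even degree, and
Proposition \ref{prop acceptable} needs less ramification at $t=1$ than we have
used so far. This gives two further results. The second makes the finiteness
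theorem of Darmon and Granville \cite{DarmonGranville95} effective in some
signatures with three odd entries, such as $(5,15,15)$ and $(7,21,21)$.

\begin{theorem}\label{thm other}
    Let $m\in\mathcal{P}$.
    \begin{enumerate}
        \item Let $f\in\Q[x]$ be separable. Assume that all complex roots of
            $f$ are real, and that $f$ has at least three roots in $\Q_3$.
            Then the rational solutions of
            \[ y^{3m}=f(x) \]
            can be computed from $f$. For each $d\geq3$, these assumptions
            hold for a positive proportion of the polynomials in $\Z[x]$ of
            degree $d$, ordered by the largest absolute value of a coefficient.
        \item Let $a,b,c$ be integers prime to $3$. Then the solutions of
            \[ ax^m+by^{3m}+cz^{3m}=0 \]
            in nonzero integers with $\gcd(x,y,z)=1$ can be computed from
            $a,b,c$.
    \end{enumerate}
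\end{theorem}
\begin{proof}
    For the first part, let $\alpha_1,\alpha_2,\alpha_3\in\Q_3$ be distinct
    roots of $f$, and put $K=\Q(\alpha_1,\alpha_2,\alpha_3)$. This field is
    totally real and is contained in $\Q_3$, so $(3m,K)$ is admissible. Choose
    $S$ such that $f\in\Z[1/S][x]$, with leading coefficient and discriminant
    units in $\Z[1/S]$. For a solution with $y\neq0$ put
    \[ t=\frac{(x-\alpha_1)(\alpha_2-\alpha_3)}{(x-\alpha_3)(\alpha_2-\alpha_1)},
       \qquad\mbox{so that}\qquad
       1-t=\frac{(x-\alpha_2)(\alpha_1-\alpha_3)}{(x-\alpha_3)(\alpha_1-\alpha_2)}. \]
    Let $v\notin S$ be a prime of $K$. If $v(x)<0$, then the three numbers
    $v(x-\alpha_i)$ are equal. If $v(x)\geq0$, then each of them is $0$ or
    $v(f(x))=3m\,v(y)$. So Proposition \ref{prop parameter} applies to $t$,
    and $t$ determines $x$. As for the proportion, the real polynomials of
    degree $d$ with $d$ distinct real roots form a nonempty open cone, and by
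    Hensel's lemma the $3$-adic condition holds if $f\equiv x^3-x\pmod3$.

    For the second part, put $t=-by^{3m}/(cz^{3m})$, so that
    $1-t=-ax^m/(cz^{3m})$. For every prime $p\nmid abc$ we have $3m|v_p(t)$
    and $m|v_p(t-1)$. For $p=3$ this shows that $t$ is suitable. For the other
    primes it is the first assumption of Proposition \ref{prop acceptable},
    since $u=3$. As before, Theorem \ref{thm height} and Lemma
    \ref{lem compare} bound $h(t)$. Finally, $t$ determines $y/z$ and $x/z^3$.
    So $x=r\gcd(y,z)^3$ for a rational number $r$ that is known up to sign.
    As $\gcd(x,y,z)=1$, the cube of $\gcd(y,z)$ divides the denominator of
    $r$, which leaves finitely many solutions to test.
\end{proof}

\begin{remark}
    By case (A), the proof of the first part also applies to $y^9=f(x)$ if $f$
    is separable and has three roots in a totally real field of odd degree,
    for instance if $f$ has a cyclic cubic factor.
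\end{remark}

\section{Necessity of the factor $3$}\label{section necessity}

It is natural to look for other exponents in (\ref{eqn curve}) that would treat
the remaining odd degrees. We used two properties of our family: the equal
multiplicities of Lemma \ref{lem hodge}, and good reduction at the primes
dividing $xyz$. For odd degrees prime to $3$ these exclude each other.

\begin{proposition}\label{prop necessity}
    Let $N>1$ be prime to $6$. Let $A_t$ be the primitive part of the Jacobian
    of a connected cover
    \[ Y^N=X^{e_0}(X-1)^{e_1}(X-t)^{e_t} \]
    whose four exponents $e_0,e_1,e_t,e_\infty$ are nonzero modulo $N$. Assume
    that every embedding of $\Q(\zeta_N)$ occurs exactly once in the Lie
    algebra of $A_t$. Then there is an $i\in\{0,1,\infty\}$ such that $A_t$
    has potentially toric reduction at every prime $v\nmid N$ at which $t$
    reduces to $i$.
\end{proposition}
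\begin{proof}
    The assumption says that $\sum_i\{je_i/N\}=2$ for all $j\in(\Z/N\Z)^*$.
    Aoki \cite{Aoki83} proved that, for $N$ prime to $6$, such a quadruple is
    a permutation of one of the form $(e,-e,e',-e')$. So
    $e_t+e_i\equiv0\pmod N$ for some $i\in\{0,1,\infty\}$, and the other two
    exponents also have sum $0$. If $t$ reduces to $i$, then every curve $C_D$
    in Lemma \ref{lem tame} has at most two branch points, so its components
    are rational.
\end{proof}

If one gives up the equal multiplicities instead, the Galois representations
have two equal Hodge--Tate weights at some places. They should then belong to
Hilbert modular forms of partial weight one, and no construction of abelian
varieties from such forms is known.

\begin{remark}
    For $N=33$, $39$ and $69$ the family exists, and Lemmas \ref{lem inertia}
    and \ref{lem permute} hold for it. What fails is
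    (\ref{eqn residue field}). When $3$ has odd order modulo $m$, the field
    $F_\pp$ contains $\mu_m$, so inertia of order $m$ no longer rules out a
    principal series. This is the only step in the proof of Theorem
    \ref{thm fermat} where the order of $3$ is used. The theorem would
    therefore hold for all odd multiples $N>3$ of $3$ if every Hilbert newform
    of parallel weight $2$ were known to come from an abelian variety.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alpoge21}
L.~Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{AlpogeLawrence24}
L.~Alp\"oge and B.~Lawrence, \emph{Conditional algorithmic Mordell},
arXiv:2408.11653.

\bibitem{Aoki83}
N.~Aoki, \emph{On some arithmetic problems related to the Hodge cycles on the
Fermat varieties}, Math. Ann. \textbf{266} (1983), 23--54.

\bibitem{AokiShioda83}
N.~Aoki and T.~Shioda, \emph{Generators of the N\'eron--Severi group of a
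Fermat surface}, Arithmetic and geometry, Vol.~I, Progr. Math., vol.~35,
Birkh\"auser, 1983, pp.~1--12.

\bibitem{BLGGT14}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy
and change of weight}, Ann. of Math. (2) \textbf{179} (2014), 501--609.

\bibitem{BouwWewers17}
I.~I. Bouw and S.~Wewers, \emph{Computing $L$-functions and semistable
reduction of superelliptic curves}, Glasg. Math. J. \textbf{59} (2017),
77--108.

\bibitem{CalegariChen24}
F.~Calegari and Q.~Chen, \emph{Fields of definition for triangle groups as
Fuchsian groups}, preprint, 2024.

\bibitem{Carayol86}
H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes
modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986),
409--468.

\bibitem{Darmon00}
H.~Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last
theorem}, Duke Math. J. \textbf{102} (2000), 413--449.

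\bibitem{DarmonGranville95}
H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and
$Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem{DeligneMostow86}
P.~Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and
non-lattice integral monodromy}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{63} (1986), 5--89.

\bibitem{Faltings83}
G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber
Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{GaudronRemond14}
\'E.~Gaudron and G.~R\'emond, \emph{Polarisations et isog\'enies}, Duke Math.
J. \textbf{163} (2014), 2057--2108.

\bibitem{vonKanel21}
R.~von K\"anel, \emph{The effective Shafarevich conjecture for abelian
varieties of $\GL_2$-type}, Forum Math. Sigma \textbf{9} (2021), e39.

\bibitem{Pazuki12}
F.~Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France
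\textbf{140} (2012), 19--49.

\bibitem{Raynaud74}
M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\ldots,p)$}, Bull. Soc.
Math. France \textbf{102} (1974), 241--280.

\bibitem{Ribet76}
K.~A. Ribet, \emph{Galois action on division points of abelian varieties with
real multiplications}, Amer. J. Math. \textbf{98} (1976), 751--804.

\bibitem{Serre68}
J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves},
Benjamin, 1968.

\bibitem{Serre72}
J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des
courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{Shimura71}
G.~Shimura, \emph{On the zeta-function of an abelian variety with complex
multiplication}, Ann. of Math. (2) \textbf{94} (1971), 504--533.

\bibitem{Taylor89}
R.~Taylor, \emph{On Galois representations associated to Hilbert modular
forms}, Invent. Math. \textbf{98} (1989), 265--280.

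\bibitem{Taylor02}
R.~Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math.
Jussieu \textbf{1} (2002), 125--143.

\end{thebibliography}

\end{document}
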